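\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Sch}{\mathbb{S}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\RG}{R\Gamma}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\br}{\operatorname{br}}

\newtheorem{thm}{Theorem}[section]
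\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Regulators for triple products of modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the weak form of Beilinson's conjecture, with classes in algebraic $K$-theory, for certain non-critical values of triple product $L$-functions $L(f\otimes g\otimes h,s)$. The levels of $f$ and $g$ are arbitrary, and $h$ is one of three fixed newforms. In particular, $f$ and $g$ may come from any two elliptic curves over $\Q$.
\end{abstract}
\maketitle

\section*{Introduction}

In \cite{Be1} and \cite{Be2}, Beilinson used modular units, and their higher weight analogue the \emph{Eisenstein symbol}, to produce classes in $K$-theory whose regulators are $L$-values. By pushing the Eisenstein symbol forward along the diagonal of a product of two modular curves, Brunault and Chida \cite{BC} proved, under mild hypotheses, the weak form of Beilinson's conjecture for $L(f\otimes g,s)$ at the integers where the regulator has rank one. Similar formulas are due to Scholl (unpublished) and to Kings, Loeffler and Zerbes \cite{KLZ}. Push-forwards of the same symbols underlie the results of \cite{Kings}, \cite{Lemma} and \cite{CLR} for other Shimura varieties. For three modular curves this construction fails: the small diagonal has codimension two, and the resulting class lies in the wrong degree.

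The purpose of this paper is to construct classes in the motivic cohomology of a product of three Kuga--Sato varieties, and to prove Beilinson's formula for the corresponding degree $8$ $L$-functions. Put
$$
h_6=\eta(2\tau)^{12},\qquad h_8=\eta(\tau)^8\eta(2\tau)^8,\qquad h_{12}=\Delta .
$$
These are newforms of weights $6,8,12$ and levels $4,2,1$, without complex multiplication.

\begin{thm}\label{intro thm}
Let $(h,m)$ be one of the pairs $(h_6,1)$, $(h_6,3)$, $(h_8,1)$, $(h_{12},1)$, and let $\ell+3$ be the weight of $h$. Let $f$ and $g$ be newforms of weights $a+2,b+2\geq 2$ and of arbitrary levels, whose characters satisfy $\chi_f\chi_g=1$. Assume that
\begin{equation}\label{range}
|a-b|\leq \ell-m\leq a+b\leq \ell+m .
\end{equation}
Then the weak form of Beilinson's conjecture holds for $L(f\otimes g\otimes h,n)$, where $n=\frac{a+b+\ell+m}{2}+3$.
\end{thm}

The integer $n$ lies at distance $(m+1)/2$ from the centre, and our classes belong to $K_{m+1}$. When $h$ has the largest of the three weights, condition \eqref{range} says exactly that the $L$-function has a \emph{simple} zero at the point symmetric to $n$. It forces $m\leq\ell$. So for $h=h_6$ the theorem covers every simple trivial zero of every self-dual triple product in which $h_6$ has the largest weight. The case $a=b=0$ gives Beilinson's formula for $L(E_1\otimes E_2\otimes h_6,6)$ and $L(\Sym^2E\otimes h_6,6)$, for all elliptic curves over $\Q$. To our knowledge, these are the first non-critical values of triple products of non-CM forms to be expressed as regulators of elements of $K$-theory.

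In place of pushing forward, we pull back a Klingen Eisenstein class from a Siegel threefold to a product of two modular curves. The use of Eisenstein cohomology to construct extensions goes back to Harder \cite{Harder}; see also \cite{BaCa}. The idea of pulling back is due to Sangiovanni Vincentelli and Skinner, who used it to construct Galois cohomology classes for the adjoint of a modular form (see the accounts in \cite{BS} and \cite{HKM}). The integral that we meet is that of Gelbart and Piatetski-Shapiro \cite{GPSR} for $\mathrm{SO}_4\times\GL_2$.

Eisenstein cohomology by itself gives extensions of Hodge structures or of Galois representations. To obtain elements of $K$-theory, one needs a Manin--Drinfeld theorem for the \emph{motive} of the Siegel threefold. This is our Theorem \ref{symbol}, a genus two analogue of the Eisenstein symbol. Its proof combines quadratic reciprocity with the functional equation of hyperelliptic curves, as in the theory of multiple Dirichlet series \cite{DP}, but at the level of motives. For the cohomology of the relevant local systems see \cite{BFG} and \cite{Pet}, and for related results on Chow rings see \cite{CL}. We construct a single class of level $2$. Its Hecke translates then reach $f$ and $g$ of every level. The geometric argument is the source of the restriction on $(h,m)$, which we have not been able to remove. As in \cite{BC}, the integrality of the classes is not considered.

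The paper is organized as follows. Section \ref{sec conj} states the conjecture, and Section \ref{sec triple} makes it explicit for triple products. In Section \ref{sec binary} we show that certain motives attached to binary forms are mixed Tate. We deduce the existence of the Klingen Eisenstein symbol in Section \ref{sec symbol} and define our classes in Section \ref{sec construction}. We evaluate the Rankin--Selberg integral in Section \ref{sec RS} and identify it with the regulator in Section \ref{sec reg}. The proof of Theorem \ref{intro thm} is completed in Section \ref{sec application}.

\section{Beilinson's conjecture}\label{sec conj}

Let $W$ be a smooth projective variety over $\Q$ and $L$ a number field. Let $M$ be a Grothendieck motive which is a direct factor of $h^w(W)\otimes L$, and let $n>w/2+1$. The Deligne cohomology of $M$ fits into an exact sequence
$$
0\to M_B(n)^+\otimes\R\to (M_{\dR}/\Fil^n)\otimes\R\to H^{w+1}_{\mathcal D}(M,n)\to 0 .
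$$
Its determinant therefore contains the $L$-line
$$
\mathcal D(M,n)=\det(M_{\dR}/\Fil^n)\otimes\det(M_B(n)^+)^{-1}.
$$
Write $r_{\mathcal D}:H^{w+1}_{\mathcal M}(W,\Q(n))\otimes L\to H^{w+1}_{\mathcal D}(M,n)$ for Beilinson's regulator followed by the projection to $M$. We only need the conjecture in rank one.

\begin{conj}[Beilinson, weak form]\label{conj}
Suppose that $H^{w+1}_{\mathcal D}(M,n)$ is free of rank one over $L\otimes\R$. Then there is a class $\xi\in H^{w+1}_{\mathcal M}(W,\Q(n))\otimes L$ such that $r_{\mathcal D}(\xi)$ generates the $L$-line $L(M,n)\cdot\mathcal D(M,n)$.
\end{conj}

Since correspondences act on motivic cohomology, this depends only on the isomorphism class of $M$. The functional equation turns it into a formula for the first derivative of the dual $L$-function at $w+1-n$; see \cite[(2.2)]{Nek}.

We shall use the categories $\DM(S)$ of constructible motives with rational coefficients and their six operations \cite{CD}. For $\mathcal F\in\DM(S)$, the direct images $\RG(S,\mathcal F)$ and $\RG_c(S,\mathcal F)$ are objects of $\DM(\Q)$. An object of $\DM(\Q)$ is \emph{mixed Tate} if it is an iterated extension of objects $\Q(j)[k]$. This property is stable under cones and direct factors. A \emph{filtration} is a finite tower of morphisms starting from $0$, and its \emph{pieces} are the successive cones. If a finite group $\Gamma$ acts on $\cN$ and $\rho$ is a rational representation of $\Gamma$, we put $\cN_\rho=\Hom_\Gamma(\rho,\cN)$. For irreducible $\rho$ we regard it as a direct factor of $\cN$. Irreducible representations of symmetric groups are denoted by partitions, $[d]$ being trivial. We write $\rho^t$ for the transposed partition and $\Sch_\lambda$ for the Schur functors.

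\section{Motives associated to triple products}\label{sec triple}

Let $Y(N)$ be the modular curve of full level $N\geq3$ over $\Q$. For a family of smooth projective curves or of abelian varieties, $\cH$ denotes its relative $h^1$, placed in degree $0$. Let $\cS_k(N)$ be Scholl's Chow motive \cite{Scholl}, whose realization is the parabolic cohomology of $\Sym^k\cH$, shifted so that this realization is in degree $0$. For $k>0$, the cone of
$$
\cS_k(N)[-1]\to\RG(Y(N),\Sym^k\cH)
$$
is a twisted and shifted Artin motive coming from the cusps \cite{Scholl}, \cite[\S3]{Wil}. The Eisenstein symbol \cite{Be2} splits this triangle. We obtain a retraction
\begin{equation}\label{retraction}
\RG(Y(N),\Sym^k\cH)\to\cS_k(N)[-1].
\end{equation}
For $k=0$ such a retraction is given by the Manin--Drinfeld theorem.

Objects of level $2$ are defined by taking invariants in level $4$. The coarse space of $Y(2)$ is $M_{0,4}$, its cusps are rational, and it carries an action of $\GL_2(\mathbb F_2)=\fS_3$. For even $k$ and a representation $\tau$ of $\fS_3$, put
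$$
\cY(k,\tau)=\RG_c(Y(2),\Sym^k\cH)_\tau .
$$
To each of our forms $h$ we attach representations $\tau_h$ of $\fS_3$ and $\rho_h$ of $\fS_6$:
$$
\begin{array}{c|ccc}
h & \ell & \tau_h & \rho_h\\ \hline
h_{12} & 9 & [3] & [6]\\
h_8 & 5 & [2,1] & [4,2]\\
h_6 & 3 & [1^3] & [3,1^3]
\end{array}
$$
The representation $\tau_h$ occurs exactly once in $S_{\ell+3}(\Gamma(2))$, and this occurrence comes from $h$. Thus $M(h):=\cS_{\ell+1}(2)_{\tau_h}$ is a shifted Chow motive lifting the Grothendieck motive of $h$. We have $M(h)^\vee\cong M(h)(\ell+2)$, and $\cY(\ell+1,\tau_h)$ is an extension of $M(h)[-1]$ by a mixed Tate motive.

From now on $f,g,h,m,n$ are as in Theorem \ref{intro thm}. Note that $\ell$ and $m$ are odd and $a+b$ is even. Let $L$ contain the coefficients of $f$ and $g$, and put
$$
M=M(f)\otimes M(g)\otimes M(h),\qquad w=a+b+\ell+4=2n-m-2 .
$$
As $\chi_f\chi_g=1$, we have $\det M(f)\otimes\det M(g)\cong L(-a-b-2)$. This gives perfect pairings $\langle\,,\rangle$ on $M(f)\otimes M(g)$, on $M(h)$ and on $M$. We normalize all pairings to be rational on de Rham realizations.

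Let $\omega_f$ generate $\Fil^{a+1}M(f)_{\dR}$. Put $\omega_f^-=F_\infty\omega_f$, where the infinite Frobenius is extended $L\otimes\C$-linearly. We use the same notation for $g$ and $h$. In terms of the Petersson norm,
\begin{equation}\label{Qh}
Q_h:=\langle\omega_h,\omega_h^-\rangle\in\pi^{\ell+2}(h,h)\,\Q^\times .
\end{equation}
Condition \eqref{range} is equivalent to
$$
\max(a+b+2,\ell+2)<n\leq\min(a,b)+\ell+3 .
$$
Hence $(M_{\dR}/\Fil^n)\otimes\C$ has the basis
$$
e_1=\omega_f^-\omega_g^-\omega_h^-,\quad e_2=\omega_f\omega_g^-\omega_h^-,\quad e_3=\omega_f^-\omega_g\omega_h^-,\quad e_4=\omega_f\omega_g\omega_h^-,\quad e_5=\omega_f^-\omega_g^-\omega_h .
$$
Since $M_B(n)^+$ has dimension $4$, the Deligne cohomology has rank one. For $r\in M_{\dR}\otimes\R$, put
$$
\beta(r)=\langle r-(-1)^nF_\infty r,\ \omega_f^-\omega_g^-\omega_h\rangle .
$$
This linear form vanishes on $\Fil^n$ and on $M_B(n)^+$, so it is defined on $H^{w+1}_{\mathcal D}(M,n)$.

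\begin{lem}\label{periods}
The form $\beta$ is injective on $H^{w+1}_{\mathcal D}(M,n)$ and maps $\mathcal D(M,n)$ onto $\pi^{-2m-4}Q_h^{-1}L$.
\end{lem}

\begin{proof}
Write $\sim$ for equality up to $L^\times$ and put $\epsilon=(-1)^n$. Complete $\omega_f$ to a basis $(\omega_f,\widetilde\omega_f)$ of $M(f)_{\dR}$, and define $Q_f$ by $\omega_f^-\equiv Q_f\widetilde\omega_f$ modulo $\omega_f$. Write $\omega_f\pm\omega_f^-$ as $c_f^\pm$ times a basis of $M(f)_B^\pm$. Do the same for $g$ and $h$; this agrees with \eqref{Qh} up to $\Q^\times$. Comparing the two rational structures on the determinants gives
$$
c:=c_f^+c_f^-c_g^+c_g^-c_h^+c_h^-\sim(2\pi i)^wQ_fQ_gQ_h .
$$
The vectors $e_k+\epsilon F_\infty e_k$, $1\le k\leq4$, form a basis of $M_B^\epsilon\otimes\C$. Their exterior product is $c^2$ times a rational generator. So a generator of $\det M_B(n)^+$ is congruent modulo $\Fil^n$ to
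$$
(2\pi i)^{4n}c^{-2}\,e_1\wedge e_2\wedge e_3\wedge(e_4+\epsilon e_5).
$$
On the other hand, $e_1\wedge\dots\wedge e_5$ is $Q_f^3Q_g^3Q_h^4$ times a generator of $\det(M_{\dR}/\Fil^n)$. The coordinate of $r=\sum r_ke_k$ with respect to a generator of $\mathcal D(M,n)$ is therefore
$$
(2\pi i)^{4n-2w}Q_fQ_gQ_h^2\,(r_4-\epsilon r_5).
$$
It remains to note that $4n-2w=2m+4$ and $\beta(r)\sim Q_fQ_gQ_h(r_4-\epsilon r_5)$.
\end{proof}

\section{Motives of spaces of binary forms}\label{sec binary}

\subsection{Reciprocity}

For even $d>0$, let $\cB_d$ be the variety of tuples $(B;x_1,\dots,x_d)$, where $B$ is a non-zero binary form of degree $d$ with divisor $\sum x_i$. It is a $\Gm$-torsor over $(\PP^1)^d$. Consider the family of open curves
$$
\pi:\{y^2=B(x)\neq0\}\to\cB_d\qquad(x\in\PP^1,\ y\in\mathcal O(d/2)_x).
$$
Let $\cK$ be the factor of $\pi_!\Q[1]$ on which $y\mapsto-y$ acts by $-1$. It is $\fS_d$-equivariant, since the curve does not depend on the order of the roots.

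\begin{lem}\label{torsor}
Let $Z'\to Z$ be a torsor under $\Gm$ or $\PGL_2$, with a commuting action of a finite group $\Gamma$. Let $\mathcal F\in\DM(Z)$ be $\Gamma$-equivariant. Then $\RG_c(Z,\mathcal F)_\rho$ is mixed Tate if and only if $\RG_c(Z',\mathcal F)_\rho$ is.
\end{lem}

\begin{proof}
Call these objects $\cN$ and $\cN'$. For $\Gm$, the object $\cN'[1]$ is the cone of the Chern class $c_1:\cN(-1)[-2]\to\cN$. This gives one implication. Conversely, $c_1^k=0$ for large $k$, so $\cN$ is a direct factor of the cone of $c_1^k$. That cone is an iterated extension of twists and shifts of $\cN'$. A $\PGL_2$-torsor factors equivariantly into an affine line bundle, a $\Gm$-torsor and a smooth conic bundle. The last has relative motive $\Q\oplus\Q(-1)[-2]$.
\end{proof}

Let $[x,x']$ be the determinant, a section of $\mathcal O(1,1)$ on $\PP^1\times\PP^1$. For even $d$ and $e$, the product $\prod_{i,j}[x_i,x'_j]$ is a section of the square of a line bundle on $(\PP^1)^d\times(\PP^1)^e$. Its square root defines a double cover of the open set $U_{d,e}$ where it does not vanish. The anti-invariant part of this cover is the \emph{Kummer motive} of the product. It is equivariant under $\PGL_2\times\fS_d\times\fS_e$.

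If $B=c\prod_i[x_i,\cdot]$, then $\prod_jB(x'_j)=c^e\prod_{i,j}[x_i,x'_j]$, and $c^e$ is a square. By the K\"unneth formula, $\cK^{\otimes e}[-e]$ is thus the pull-back to $\cB_d$ of the direct image with compact support of the Kummer motive under $U_{d,e}\to(\PP^1)^d$. Because of the shift, the permutations of the $x'_j$ act by the symmetries of $\cK^{\otimes e}$ multiplied by the sign. This description also shows that even tensor powers of $\cK$ descend along the $\Gm$- and $\PGL_2$-torsors used below.

\begin{lem}\label{reciprocity}
Let $\rho$ and $\lambda$ be partitions of the even integers $d$ and $e$. Then $\RG_c(\cB_d,\Sch_\lambda\cK)_\rho$ is mixed Tate if and only if $\RG_c(\cB_e,\Sch_{\rho^t}\cK)_{\lambda^t}$ is.
\end{lem}

\begin{proof}
Up to shift, each is the $\rho\boxtimes\lambda^t$-part of $\RG_c$ of a $\Gm$-torsor over $U_{d,e}$, with coefficients in the Kummer motive. Apply Lemma \ref{torsor}.
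\end{proof}

\subsection{The functional equation}

We stratify $\cB_d$ according to which roots coincide. On a stratum $S$, let $u$ and $v$ be the numbers of distinct roots of odd and of even multiplicity. Then $u$ is even and $u+2v\leq d$. If $u\geq2$, the normalization of $y^2=B(x)$ is a smooth curve over $S$ of genus $u/2-1$. By localization, $\cK|_S$ is an extension of its motive $\cH$ by $\varepsilon_1\oplus\dots\oplus\varepsilon_v$. Here $\varepsilon_k$ is the anti-invariant part of the fibre above the $k$-th even root, so $\varepsilon_k^{\otimes2}=\Q$. K\"unnemann's theorems \cite{Kun1}, \cite{Kun2}, applied to the Jacobian, give canonical isomorphisms
\begin{equation}\label{lefschetz}
\textstyle\bigwedge^k\cH\cong\bigl(\bigwedge^{u-2-k}\cH\bigr)(u/2-1-k),
\end{equation}
both sides being zero for $k>u-2$.

\begin{lem}\label{conics}
Let $S$ be a stratum.
\begin{enumerate}
\item If $u\leq2$, then $\RG_c(S,\cK^{\otimes e})$ is mixed Tate for every even $e$.
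\item If $u\geq2$ and $\mathcal F$ is a tensor product of zero or two factors taken from $\cH,\varepsilon_1,\dots,\varepsilon_v$, then $\RG_c(S,\mathcal F)$ is mixed Tate.
\end{enumerate}
\end{lem}

\begin{proof}
Up to a $\Gm$-torsor and a shift, each object is $\RG_c$ of a subvariety of a power of $\PP^1$, defined by equalities and inequalities between the coordinates $t_k$. The coefficients are either constant or the Kummer motive of a product $\prod_{j\in J}[t_1,t_j][t_2,t_j]$ with $|J|$ even. In (1), $t_1$ and $t_2$ are the odd roots. In (2), the $t_j$ with $j\in J$ are the odd roots, while each of $t_1,t_2$ is an even root or the variable $x$ of a factor $\cH$.

On the locus $t_1=t_2$ the Kummer motive is constant. On its complement we pass to the $\Gm$-torsor of coordinates on $\PP^1$ in which $(t_1,t_2)=(0,\infty)$. This splits off a factor $\PGL_2$ and leaves the Kummer motive of $\prod_{j\in J}t_j$. In all cases, localization along the diagonals and the divisors $t_k=0,\infty$ reduces us to products of copies of $\PP^1$ and $\Gm$. Each factor carries either the constant motive or the Kummer motive of the coordinate of $\Gm$, and the latter has $\RG_c=0$.
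\end{proof}

\begin{prop}\label{tate}
Let $d,e>0$ be even, and let $\rho$ be a partition of $d$ whose first row has length $r\geq\frac{d+e}{2}-2$. Then $\RG_c(\cB_d,\cK^{\otimes e})_\rho$ is mixed Tate.
\end{prop}

\begin{proof}
The motive $\Sch_{\rho^t}\cK$ is a direct factor of $\bigwedge^r\cK\otimes\cK^{\otimes(d-r)}$. By Lemma \ref{reciprocity}, it suffices to show that the latter has mixed Tate $\RG_c$ on every stratum of $\cB_e$. By Lemma \ref{conics}(1) we may assume $u>2$. There $\bigwedge^r\cK$ has a filtration whose pieces are products of $\bigwedge^{r-k}\cH$ with $k\leq v$ of the $\varepsilon$'s. We apply \eqref{lefschetz}. Each non-zero piece of $\bigwedge^r\cK\otimes\cK^{\otimes(d-r)}$ becomes a twisted direct factor of a product of
$$
(u-2-r+k)+k+(d-r)\leq d+e-2r-2\leq2
$$
factors $\cH$ or $\varepsilon$. This number is even, so Lemma \ref{conics}(2) applies.
\end{proof}

\begin{cor}\label{genus one}
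Let $k$ be even. The motive $\cY(k,\tau)$ is mixed Tate if $\tau=[3]$ and $k\leq8$, if $\tau=[2,1]$ and $k\leq4$, or if $\tau=[1^3]$ and $k\leq2$.
\end{cor}

\begin{proof}
The case $k=0$ is clear. The inflations of these representations to $\fS_4$ are $[4]$, $[2,2]$ and $[1^4]$, so Proposition \ref{tate} applies with $(d,e)=(4,k)$. All strata of $\cB_4$ except the open one have $u\leq2$. The Jacobian of $y^2=B(x)$ maps the open stratum to $Y(2)$, equivariantly for $\fS_4\to\fS_3$. On coarse spaces this map is the composite of a $\Gm$-torsor and a $\PGL_2$-torsor. We conclude by Lemmas \ref{conics} and \ref{torsor}.
\end{proof}

\subsection{Sextics}

The strata of $\cB_6$ with $u>2$ are of three kinds. There is the open stratum $\cB^\circ$. There are the strata with one double and four simple roots, whose union we call $\cB'$. Finally there are those with one triple and three simple roots, whose union we call $\cB''$.

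The quotient of $\cB'$ by $\Gm$ and $\PGL_2$ consists of $15$ copies of $M_{0,5}$. One of them has stabilizer $\fS_2\times\fS_4$, and $\fS_2$ acts trivially on it and on $\cK$. The $\rho$-part of $\RG_c$ of this quotient is therefore the $\sigma$-part of $\RG_c$ of $M_{0,5}$, where $\sigma=\rho^{\fS_2}$. For a representation $\sigma$ of $\fS_4$, let $\overline\sigma$ be its invariants under the normal subgroup of order $4$, viewed as a representation of $\fS_3$.

\begin{lem}\label{nodal}
If $k$ is odd, then $\RG_c(M_{0,5},\Sym^k\cH\otimes\varepsilon^{\otimes k})_\sigma$ is isomorphic to
$$
\cY(k+1,\overline\sigma)[-1]\oplus\cY(k-1,\overline\sigma)(-1)[-1].
$$
If $k$ is even, it is an extension of $\cY(k,\overline\sigma)(-1)[-2]$ by $\cY(k,\overline{\sigma\otimes[3,1]})[-1]$.
\end{lem}

\begin{proof}
Push forward along the map $M_{0,5}\to M_{0,4}$ which forgets the double root. The fibre is $\PP^1$ minus the four simple roots. On it, $\varepsilon$ is the anti-invariant part of the double cover of genus one, and has direct image $\cH[-1]$. The direct image of $\Q$ is an extension of $\Q(-1)[-2]$ by the representation $[3,1]$ placed in degree $1$.
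\end{proof}

\begin{prop}\label{sextics}
For the four pairs $(h,m)$, the motive $\RG_c(\cB_6,\Sch_{(\ell,m)}\cK)_{\rho_h}$ is mixed Tate.
\end{prop}

\begin{proof}
For $m=1$ this is Proposition \ref{tate}, with $(e,r)=(10,6)$, $(6,4)$ or $(4,3)$.

Let $\ell=m=3$. By Lemma \ref{reciprocity}, it suffices to treat $\RG_c(\cB_6,\mathcal F)_{[2^3]}$, where $\mathcal F=\bigwedge^3\cK\otimes\cK^{\otimes3}$. We compare $\mathcal F$ with $\mathcal F'=\cK^{\otimes4}(-1)$. By \eqref{lefschetz} they are isomorphic on $\cB^\circ$.

For both motives, the other strata contribute mixed Tate motives to the $[2^3]$-part. For $u\leq2$ this is Lemma \ref{conics}. The locus $\cB''$ contributes nothing, because $[2^3]$ has no $\fS_3$-invariants. On $\cB'$ we have $\bigwedge^3\cK=\varepsilon(-1)$, so the pieces of $\mathcal F$ and $\mathcal F'$ are twists of $\Sym^k\cH\otimes\varepsilon^{\otimes k}$ with $k\leq4$. Here $\sigma=[2,2]$, $\overline\sigma=[2,1]$ and $\overline{\sigma\otimes[3,1]}=0$. Lemma \ref{nodal} produces only motives $\cY(k',[2,1])$ with $k'\leq4$, and Corollary \ref{genus one} applies.

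It remains to see that $\RG_c(\cB_6,\cK^{\otimes4})_{[2^3]}$ is mixed Tate. By Lemma \ref{reciprocity} again, it suffices to consider $\RG_c(\cB_4,\Sch_{(3,3)}\cK)$. Now $\Sch_{(3,3)}\cK=\Q(-3)$ on the open stratum of $\cB_4$, and the other strata have $u\leq2$.
\end{proof}

\section{Klingen Eisenstein symbols}\label{sec symbol}

\subsection{The motive of the Siegel threefold}

Let $X(N)$ be the moduli space over $\Q$ of principally polarized abelian surfaces with full level $N$ structure. Let $V=\Sch_{(\ell,m)}\cH$. We realize it as the direct factor of $\cH^{\otimes(\ell+m)}$ whose realization is spanned by the tensors $x^{\otimes(\ell-m)}\otimes(x\wedge y)^{\otimes m}$, where $x\wedge y=x\otimes y-y\otimes x$. A level $2$ structure on a curve of genus two is an ordering of its Weierstrass points. This identifies $\GSp_4(\mathbb F_2)$ with $\fS_6$. Put
$$
\cN=\RG(X(2),V)_{\rho_h}.
$$

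\begin{prop}\label{structure}
The motive $\cN$ has a filtration in which one piece is $M(h)(-m-1)[-3]$ and all the others are mixed Tate.
\end{prop}

\begin{proof}
Write $\rho=\rho_h$. By Poincar\'e duality, it is equivalent to prove the same statement for $\RG_c(X(2),V)_\rho$, with the piece $M(h)[-3]$. Call a representation $\tau$ of $\fS_3$ \emph{allowed} if its constituents have at most as many rows as $\tau_h$. The restriction of $\rho$ to $\fS_3$ is allowed. By Corollary \ref{genus one},
\begin{equation}\label{allowed}
\cY(k,\tau)\text{ is mixed Tate if $\tau$ is allowed and $k\leq\ell-1$ is even.}
\end{equation}

The coarse space of $X(2)$ is the union of $M_{0,6}$ and ten copies of $Y(2)\times Y(2)$. On the latter, $V$ is a sum of twists of $\Sym^{k_1}\cH\boxtimes\Sym^{k_2}\cH$ with $k_1,k_2\leq\ell$. Because of the automorphisms $\pm1$ of each factor, only even $k_1,k_2$ contribute. By \eqref{allowed}, this locus gives a mixed Tate motive. So we only have to consider $M_{0,6}$.

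On $\cB''$ we have $\Sch_{(\ell,m)}\cK=\Sym^{\ell-m}\cH(-m)$. Up to torsors, its contribution to $\RG_c(\cB_6,\Sch_{(\ell,m)}\cK)_\rho$ is $\cY(\ell-m,\rho^{\fS_3})(-m)$, which is mixed Tate. By Proposition \ref{sextics} and Lemma \ref{conics}, so is the contribution of the open set $\cB^\circ\cup\cB'$. We divide this open set by $\Gm$ and $\PGL_2$, using Lemma \ref{torsor}. The localization triangle then shows that $\RG_c(M_{0,6},V)_\rho$ is an extension of a mixed Tate motive by
$$
\RG_c(M_{0,5},\Sch_{(\ell,m)}\cK)_\sigma[-1],\qquad\sigma=\rho^{\fS_2}.
$$
Pieri's rule gives the following representations:
$$
\begin{array}{c|ccc}
h&\sigma&\overline\sigma&\overline{\sigma\otimes[3,1]}\\ \hline
h_{12}&[4]&[3]&0\\
h_8&[4]+[3,1]+[2,2]&[3]+[2,1]&[3]+[2,1]\\
h_6&[2,1^2]+[1^4]&[1^3]&[2,1]+[1^3]
\end{array}
$$
Those in the last two columns are allowed. On $M_{0,5}$, the motive $\Sch_{(\ell,m)}\cK$ has a filtration with pieces
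$$
(\Sym^{k}\cH\otimes\varepsilon^{\otimes k})(-\mu_2),\qquad k=\mu_1-\mu_2,\quad \ell\geq\mu_1\geq m\geq\mu_2\geq0 .
$$
Only $(\mu_1,\mu_2)=(\ell,0)$ has $k=\ell$. By Lemma \ref{nodal} and \eqref{allowed}, all the resulting terms are mixed Tate except for one copy of $\cY(\ell+1,\overline\sigma)[-2]$. Finally $\overline\sigma=\tau_h$, apart from a summand $[3]$ when $h=h_8$, and $\cY(6,[3])$ is mixed Tate.
\end{proof}

\subsection{Eisenstein series}

Let $Z=(Z_{jk})$ vary in the Siegel half-space $\mathfrak H_2$, and put
$$
T=2\pi iZ,\qquad Y=-T-\overline T,\qquad R=\det Y/Y_{11}.
$$
Let $\omega_k=2\pi i\,dz_k$ ($k=1,2$) be the standard forms on $\C^2/(\Z^2+Z\Z^2)$. There are flat real sections $\delta_1,\delta_2$ of $\cH$ such that
\begin{equation}\label{frame}
d\omega_j=\sum_kdT_{jk}\,\delta_k,\qquad \omega_j+\overline\omega_j=-\sum_kY_{jk}\delta_k,
\end{equation}
and $\langle\omega_j,\delta_k\rangle$ is $1$ for $j=k$ and $0$ otherwise. Given a holomorphic function $F$ on the upper half-plane, put
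$$
\theta=F(Z_{11})\,dT_{11}\wedge dT_{12},\qquad v(t)=\omega_1^{\otimes(\ell-m)}\otimes\bigl(\omega_1\wedge(\omega_2+t\delta_2)\bigr)^{\otimes m}.
$$
We define three forms with values in $V$:
$$
E_0=v(0)\,\theta\wedge dT_{22},\qquad \Phi_0=\Bigl(\int_0^Rv(t)\,dt\Bigr)\theta,\qquad E_0'=v(R)\,\theta\wedge\overline\partial R .
$$
The \emph{type} of such a form is the sum of its bidegree and the Hodge type of its values. Thus $E_0$ has type $(\ell+m+3,0)$.

\begin{lem}\label{primitive}
We have $E_0+d\Phi_0=E_0'$, and $E_0'$ has type $(\ell+2,m+1)$.
\end{lem}

\begin{proof}
Modulo $dT_{11}$ and $dT_{12}$, we have $dv(t)=v'(t)\,dT_{22}$ for fixed $t$, and $\partial R=-dT_{22}$. Hence
$$
d\Phi_0=\bigl((v(R)-v(0))\,dT_{22}+v(R)\,dR\bigr)\wedge\theta=E_0'-E_0 .
$$
Put $c=Y_{12}/Y_{11}$. By \eqref{frame}, $\omega_2-c\omega_1+R\delta_2=-(\overline\omega_2-c\overline\omega_1)$. So $v(R)$ has Hodge type $(\ell,m)$.
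\end{proof}

Let $G=\GSp_4$, and let $P$ be the stabilizer of the line spanned by the second basis vector. For an element of $P$, let $x$ be its eigenvalue on this line and $A\in\GL_2$ its action on the quotient $\text{line}^\perp/\text{line}$. Let $\pi_h$ be the finite part of the unitary automorphic representation generated by $h$, viewed as a space of holomorphic cusp forms. Using unnormalized induction, put
$$
I=\operatorname{Ind}_{P(\A_f)}^{G(\A_f)}\bigl(\pi_h(A)\,|x^2/\det A|^{(m+3)/2}\bigr).
$$
We twist the action of $G(\A_f)$ on the cohomology of the tower by an integral power of the norm of the similitude, so that rational scalars act trivially. This is possible because $\ell+m$ is even.

The unipotent radical of $P(\R)$ fixes $\omega_1$, $\delta_2$, $R$ and $\theta$, and it changes $\omega_2$ by a multiple of $\omega_1$. It therefore fixes $E_0$, $\Phi_0$ and $E_0'$. These forms depend $\mathrm{SL}_2(\R)$-equivariantly on $F$, taken in weight $\ell+3$. All three are multiplied by $x^{m+3}$ under $\operatorname{diag}(1,x,1,x^{-1})$. So for $\phi\in I$, taking $F=\phi(y)$ at $y\in G(\A_f)$ gives $P(\Q)^+$-invariant forms on $\mathfrak H_2\times G(\A_f)$. Summing over $P(\Q)^+\backslash G(\Q)^+$, we obtain Eisenstein series $E(\phi)$, $\Phi(\phi)$ and $E'(\phi)$.

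For $m=3$ the sums converge absolutely. For $m=1$ we insert the factor $|x^2/\det A|^z$, extended by the Iwasawa decomposition. The sums then converge for $\operatorname{Re}z>0$. Their continuation is holomorphic at $z=0$ because their constant term is (see \cite[Ch.~IV]{MW}). Indeed, that term involves $L(\Ad h,2+2z)/L(\Ad h,3+2z)$ and finitely many local intertwining integrals, which converge since $h$ is tempered. We evaluate at $z=0$. In both cases the formation of Eisenstein series commutes with the Lie algebra, so
\begin{equation}\label{EEprime}
E(\phi)+d\Phi(\phi)=E'(\phi),
\end{equation}
and types are preserved. The form $E(\phi)$ is holomorphic, with constant term $E_0$ along $P$. By the Koecher principle and the degeneration of the Hodge spectral sequence \cite[Ch.~VI]{FC}, the map $\phi\mapsto E(\phi)$ embeds $I$ in $\varinjlim_N\Fil^{\ell+m+3}H^3_{\dR}(X(N),V)\otimes\C$.

\subsection{Lifting to motives}

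Write $\mathrm H$ for the total Hodge realization \cite{Huber}. The next lemma uses the weight formalism of Bondarko \cite{Bon}.

\begin{lem}\label{splitting}
Let $\cN\in\DM(\Q)$ have a filtration whose pieces are mixed Tate, except for one piece $M_0$. Assume that $M_0$ is a shifted Chow motive and that $\mathrm H(M_0)$ is pure of odd weight. Let $t$ be an endomorphism of $\cN$ such that $\mathrm H(t)$ is an idempotent whose image is pure of odd weight. Then there is a morphism $M_0\to\cN$ whose realization has the same image as $\mathrm H(t)$.
\end{lem}

\begin{proof}
We may assume that every piece has the form $C[k]$, where $C$ is a Chow motive. Call $k$ its \emph{level}. For Chow motives we have
\begin{equation}\label{orth}
\Hom(C[k],C'[k'])=0\qquad(k'>k).
\end{equation}
So an extension of one piece by another of the same or higher level splits. We can thus reorder the pieces by increasing level. This gives a tower $\cN_{\leq k}$ with cones $C_k[k]$, where each $C_k[k]$ is a direct sum of the given pieces.

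Suppose that a boundary map $C_k\to C_{k-1}$ has a non-zero component between two Tate summands. This component is an isomorphism, so we may make the two pieces adjacent and delete them. After finitely many such steps, all boundary maps have zero realization, since the components involving $M_0$ have zero realization by parity. The higher differentials of the spectral sequence of the tower vanish for weight reasons. Hence every $\mathrm H(\cN_{\leq k})$ injects into $\mathrm H(\cN)$ and surjects onto $\mathrm H(C_k[k])$.

Let $k_0$ be the level of $M_0$, and let $k<k_0$. By \eqref{orth}, the restriction of $t$ to $\cN_{\leq k}$ factors through an endomorphism $t_k$ of $\cN_{\leq k}$. As $\cN_{\leq k}$ is mixed Tate, $\mathrm H(t_k)=0$. By \eqref{orth} again, $t_k$ induces an endomorphism of $C_k$, whose realization is zero. This endomorphism vanishes, because $C_k$ is a sum of powers of the Lefschetz motive. So $t_k$ factors through $\cN_{\leq k-1}$.

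It follows that some power of $t$ vanishes on $\cN_{\leq k_0-1}$. This power factors through the cone $\cN'$ of $\cN_{\leq k_0-1}\to\cN$. Now $M_0$ is a summand of the lowest piece of $\cN'$, and we obtain $M_0\to\cN'\to\cN$. The quotient $\mathrm H(\cN')/\mathrm H(M_0)$ has only even weights, so the composite has the required image.
\end{proof}

\begin{thm}\label{symbol}
For each of the four pairs $(h,m)$ there is a morphism in $\DM(\Q)$
$$
\mathrm{Eis}_h:M(h)(-m-1)[-3]\to\cN\subset\RG(X(2),V)
$$
whose de Rham realization sends $\omega_h$ to $E(\phi_0)$, for a vector $\phi_0$ which generates $I$.
\end{thm}

\begin{proof}
The level $2$ vectors of $I$ form the representation of $\fS_6$ induced from the level $2$ vectors of $\pi_h$. The inducing subgroup is $P(\mathbb F_2)=\fS_2\times\fS_4$, acting through $\fS_4\to\fS_3$. By Pieri's rule, this induced representation contains $\rho_h$. So there is a vector $\phi_0\neq0$ with $E(\phi_0)\in\mathrm H(\cN)\otimes\C$.

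It is an eigenvector, with rational eigenvalues, for the spherical Hecke algebra at $p=3$. Its spin Satake parameters are $\alpha_p^{\pm1}p^{\pm(m+1)/2}$, where $\alpha_p^{\pm1}$ are the parameters of $h$ and $|\alpha_p|=1$. Choose a Hecke operator $t$ with rational coefficients which projects $\mathrm H(\cN)$ onto the corresponding generalized eigenspace. It acts on $\cN$ by correspondences.

By the congruence relation \cite[VII.4]{FC}, Frobenius at $p$ is annihilated on \'etale cohomology by the Hecke polynomial. Its eigenvalues on our eigenspace are thus among the numbers
$$
p^{(\ell+m+3)/2}\,\alpha_p^{\pm1}\,p^{\pm(m+1)/2}.
$$
Their absolute values are odd powers of $\sqrt p$, so the eigenspace has no Tate constituent. By Proposition \ref{structure}, it is the realization of $M(h)(-m-1)$. In particular its $\Fil^{\ell+m+3}$ is the line spanned by $E(\phi_0)$. Lemma \ref{splitting} now gives $\mathrm{Eis}_h$, after rescaling $\phi_0$.

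In normalized terms, each local factor $I_p$ is induced from $|\cdot|^{m+1}$ and a twist of the tempered representation $\pi_{h,p}$. By \cite{ST} (see \cite[\S2.2]{RS}), it is irreducible unless $m=1$ and $\pi_{h,p}$ is a twist of the Steinberg representation. As $\pi_{h_6,2}$ is supercuspidal, the only exception is $h=h_8$, $p=2$. There the only non-zero proper subrepresentation is an unramified twist of the Steinberg representation of $G(\Q_2)$. Its level $2$ vectors form the irreducible representation of $\fS_6$ of dimension $16$, which is not $[4,2]$. Hence $\phi_0$ generates $I$ in every case.
\end{proof}

Put $I_\Q=\Q[G(\A_f)]\phi_0$. The forms $E(\phi)$ with $\phi\in I_\Q$ are defined over $\Q$ and span $E(I)$. So $I_\Q$ is a $\Q$-structure on $I$.

\section{Construction of classes in motivic cohomology}\label{sec construction}

Let $H=\GL_2\times_{\det}\GL_2\subset G$. Its Shimura surface of level $N$ is the open and closed subvariety $S=Y(N)\times_{\mu_N}Y(N)$ of $Y(N)^2$. The product of the two elliptic curves defines a map $\iota:S\to X(N)$, with $\iota^*\cH=\cH_1\oplus\cH_2$. Put
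$$
j=\frac{\ell+m-a-b}{2},\qquad j'=m-j .
$$
By \eqref{range}, the integers $j$, $j'$, $a-j'$ and $b-j'$ are non-negative, and the last two have sum $\ell-m$. We define a morphism
$$
\br:\iota^*V\subset(\cH_1\oplus\cH_2)^{\otimes(\ell+m)}\to V':=(\Sym^a\cH_1\otimes\Sym^b\cH_2)(-j)
$$
as follows. Of the first $\ell-m$ factors, project $a-j'$ to $\cH_1$ and $b-j'$ to $\cH_2$. Of the remaining $m$ pairs, project $j'$ to $\cH_1\otimes\cH_2$. Project the other $j$ pairs to $\cH_1\otimes\cH_1$ and contract them to $\Q(-1)$. Then symmetrize.

Let $\phi\in I_\Q$. Choose an element of $\Q[G(\A_f)]$ which sends $\phi_0$ to $\phi$. For sufficiently divisible $N$, it defines a morphism $\cN\to\RG(X(N),V)$. Composing with $\br\circ\,\iota^*$, we obtain
$$
u_\phi:\cN\to\RG(S,V').
$$

\begin{defn}
Let $\Xi(\phi)$ be the composite of $u_\phi\circ\mathrm{Eis}_h$ with extension by zero to $Y(N)^2$ and the two retractions \eqref{retraction}:
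$$
\Xi(\phi):M(h)(-m-1)[-3]\to(\cS_a(N)\otimes\cS_b(N))(-j)[-2].
$$
\end{defn}

The motive $\cS_a(N)\otimes\cS_b(N)\otimes M(h)$ is a direct factor of $\RG(W,\Q)[w]$, where $W$ is a product of three smooth projective Kuga--Sato varieties. Since $M(h)^\vee=M(h)(\ell+2)$ and $\ell+m+3-j=n$, we have
$$
\Xi(\phi)\in H^{w+1}_{\mathcal M}(W,\Q(n))=K_{m+1}(W)^{(n)}_\Q .
$$
The class may depend on the choice made above, but its regulator will not. To project to $M$, we use the transpose of the inclusion of $M(f)\otimes M(g)$ in $\cS_a(N)\otimes\cS_b(N)\otimes L$, with respect to $\langle\,,\rangle$ and Poincar\'e duality.

\section{The Rankin--Selberg integral}\label{sec RS}

We view $\omega_f^-\omega_g^-$ as an antiholomorphic cuspidal $2$-form on $S(\C)$. Pairing the coefficients by $\langle\,,\rangle$, we put
$$
J(\phi)=\frac1{(2\pi i)^2}\int_{S(\C)}\br(\iota^*\Phi(\phi))\wedge\omega_f^-\omega_g^-\ \in L\otimes\C .
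$$

\begin{prop}\label{zeta}
There exists $\phi\in I_\Q$ such that
$$
J(\phi)\in\frac{L(f\otimes g\otimes h,n)}{L(\Ad h,m+2)}\cdot L^\times .
$$
\end{prop}

The proof occupies the rest of this section. We use Haar measures on the finite adelic groups which give rational volume to compact open subgroups.

\subsection{Unfolding}

The group $H(\Q)^+$ has three orbits on $P(\Q)^+\backslash G(\Q)^+=\PP^3(\Q)$. Two of them consist of the lines lying in one of the two symplectic planes. A term indexed by such a line is invariant under the adelic points of a non-trivial unipotent subgroup of one factor of $H$. So these orbits contribute zero, by cuspidality of $f$ and $g$.

The third orbit is represented by the element $\gamma\in G(\Z)$ of the Siegel Levi subgroup with upper left block $\left(\begin{smallmatrix}1&-1\\0&1\end{smallmatrix}\right)$. It corresponds to the line spanned by the sum of the first two basis vectors, and
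$$
\gamma\cdot\begin{pmatrix}\tau_1&0\\0&\tau_2\end{pmatrix}=\begin{pmatrix}\tau_1+\tau_2&-\tau_2\\-\tau_2&\tau_2\end{pmatrix}.
$$
The stabilizer of this line in $H$ is generated by the scalars $Z_G$, the upper unipotent subgroup $U$, and the pairs $(\operatorname{diag}(\nu,1),\operatorname{diag}(\nu,1))$.

For the two elliptic curves, define $T_k$, $Y_k$, $\omega_k'$ and $\delta_k'$ ($k=1,2$) as in \eqref{frame}. For $y\in G(\A_f)$, let $W_\phi(y)$ be the coefficient of $e^{2\pi i\tau}$ in the cusp form $\phi(y)$. For $y\in H(\A_f)$, let $W_{f,g}(y)$ be the coefficient of
$$
e^{\overline T_1+\overline T_2}\,(\overline\omega_1')^a(\overline\omega_2')^b\,d\overline T_1\wedge d\overline T_2
$$
in the translate of $\omega_f^-\omega_g^-$ by $y$. The Fourier expansion of $\phi(y)$ is a sum over $\nu\in\Q_{>0}$, which we unfold against the torus in the stabilizer. Integration over $U(\Q)\backslash U(\A)$ then picks out $W_{f,g}$. Up to a non-zero rational factor, we find $J(\phi)=J_\infty J_{\mathrm{fin}}(\phi)$, where
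$$
J_{\mathrm{fin}}(\phi)=\int_{(Z_GU)(\A_f)\backslash H(\A_f)}W_\phi(\gamma y)\,W_{f,g}(y)\,dy
$$
and
$$
J_\infty=\int_0^\infty\!\!\int_0^\infty\!\!\int_0^R\bigl\langle\br\gamma^*v(t),(\overline\omega_1')^a(\overline\omega_2')^b\bigr\rangle\,e^{-Y_1-Y_2}\,dt\,dY_1\,dY_2 .
$$
Here we have used $(2\pi i)^{-1}dT_k\wedge d\overline T_k=-d(\operatorname{Re}\tau_k)\wedge dY_k$. For $m=1$, we unfold with $\operatorname{Re}z>0$ and let $z$ tend to $0$. This is legitimate because cusp forms decrease rapidly and, as the formulas below show, the unfolded integrals converge absolutely near $z=0$.

\subsection{The archimedean factor}

After pulling back by $\gamma$, we have
$$
\omega_1=\omega_1'-\omega_2',\qquad\omega_2=\omega_2',\qquad\delta_2=\delta_1'+\delta_2',\qquad R=\frac{Y_1Y_2}{Y_1+Y_2}.
$$
Moreover $\langle\omega_k',\overline\omega_k'\rangle=-Y_k$ and $\langle\delta_k',\overline\omega_k'\rangle=1$. So the first $\ell-m$ factors of $v(t)$ contribute $\pm Y_1^{a-j'}Y_2^{b-j'}$.

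The component of $\omega_1\wedge(\omega_2+t\delta_2)$ in $\cH_1\otimes\cH_1$ is $t\,\omega_1'\wedge\delta_1'$, which contracts to $2t$. Its component in $\cH_1\otimes\cH_2$ is $\omega_1'\otimes(\omega_2'+t\delta_2')+t\,\delta_1'\otimes\omega_2'$. The pairing of the latter with $\overline\omega_1'\otimes\overline\omega_2'$ is $(Y_1+Y_2)(R-t)$. Therefore
\begin{align*}
\pm J_\infty&=2^j\iiint Y_1^{a-j'}Y_2^{b-j'}(Y_1+Y_2)^{j'}\,t^j(R-t)^{j'}e^{-Y_1-Y_2}\,dt\,dY_1\,dY_2\\
&=2^j\,\mathrm B(j+1,j'+1)\,\mathrm B(a+j+2,b+j+2)\,\Gamma(n),
\end{align*}
where $\mathrm B$ is the beta function. This is a non-zero rational number.

\subsection{The unramified factors}

Let $\Sigma$ consist of $2$ and the primes dividing the levels of $f$ and $g$. We take $\phi$ spherical outside $\Sigma$. Let $p\notin\Sigma$, and let $t_f,t_g,t_h$ be the unitary Satake classes at $p$. Since $\chi_f\chi_g=1$, we may rescale $t_f$ and $t_g$ by inverse scalars so that they lie in $\mathrm{SL}_2(\C)$. Let $s_k$ be the character of $\Sym^k\C^2$.

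By the Iwasawa decomposition, the local integral is a sum over diagonal elements $y$ modulo scalars. Let $y$ have similitude $\nu$ and eigenvalues $x_1,x_2$ on the first two basis vectors. Let $k_i$ be the valuation of $x_i^2/\nu$, so that $k_1\equiv k_2\bmod 2$. The measure contributes $p^{k_1+k_2}$. The normalized function $W_{f,g}$ vanishes unless $k_1,k_2\geq0$, and then
$$
W_{f,g}(y)=p^{-(k_1+k_2)/2}s_{k_1}(t_f)s_{k_2}(t_g).
$$
Now take the Iwasawa decomposition of $\gamma y$ inside the Siegel Levi subgroup. Its component in $P$ has $|x|=\min(|x_1|,|x_2|)$. Hence $x^2/\det A$ has valuation $k_+=\max(k_1,k_2)$. Up to scalars and units, $A=\operatorname{diag}(p^{k_-},1)$ with $k_-=\min(k_1,k_2)$. Thus
$$
W_\phi(\gamma y)=p^{-(m+3)k_+/2-k_-/2}s_{k_-}(t_h).
$$
With $X=p^{-(m+2)/2}$, the local integral equals
\begin{equation}\label{local sum}
\sum_{k_1\equiv k_2\ (2)}s_{k_1}(t_f)\,s_{k_2}(t_g)\,s_{k_-}(t_h)\,X^{k_+}.
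\end{equation}

We evaluate this sum by the theory of harmonic polynomials for $\mathrm O_4\times\GL_2$ \cite{KV}. The symmetric algebra of $\C^4\otimes\C^2$ is the tensor product of the $\mathrm O_4$-invariants, which form the symmetric algebra of $\Sym^2\C^2$, and the harmonic polynomials. The latter decompose as $\bigoplus_{\mu_1\geq\mu_2\geq0}O_\mu\boxtimes\Sch_\mu\C^2$. As a representation of $\mathrm{SL}_2\times\mathrm{SL}_2$, the space $O_\mu$ is $\Sym^{\mu_1+\mu_2}\boxtimes\Sym^{\mu_1-\mu_2}$, together with the same product in the opposite order when $\mu_2>0$. So \eqref{local sum} is the graded character of the harmonic polynomials, namely
$$
\frac{\det(1-X^2\Sym^2t_h)}{\det(1-X\,t_f\otimes t_g\otimes t_h)}.
$$
As $n-w/2=(m+2)/2$, the product over $p\notin\Sigma$ is $L^\Sigma(f\otimes g\otimes h,n)/L^\Sigma(\Ad h,m+2)$. The omitted Euler factors lie in $L^\times$, by local-global compatibility and temperedness.

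\subsection{The ramified factors}

Let $I_c$ be the space of $\phi\in I$ which are spherical outside $\Sigma$ and for which $y\mapsto W_\phi(\gamma y)$ has compact support on $H(\Q_\Sigma)$ modulo $Z_GU$. For such $\phi$, the factor $J_\Sigma(\phi)$ of $J_{\mathrm{fin}}(\phi)$ at $\Sigma$ is a finite sum.

The sections supported on the open set $P\gamma H$ form the representation of $H(\Q_\Sigma)$ compactly induced from the stabilizer of our line. The Kirillov model of $\pi_{h,p}$ contains all locally constant functions of compact support on $\Q_p^\times$. By induction in stages, the functions $W_\phi(\gamma\,\cdot)$ with $\phi\in I_c$ include every smooth function which has compact support modulo $Z_GU$ and transforms by the relevant character of $Z_GU$. Since $W_{f,g}\neq0$, the linear form $J_\Sigma$ is non-zero on $I_c$.

Let $\sigma\in\operatorname{Aut}(\C)$ act on $I=I_\Q\otimes\C$ and on $L\otimes\C$ through the second factor. The number $W_\phi(y)$ is the Fourier coefficient of index $\operatorname{diag}(1,0)$ of the translate of $E(\phi)$ by $y$. The $q$-expansion principle \cite[Ch.~V]{FC} gives
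$$
\sigma(W_\phi(y))=W_{\sigma\phi}(t_\sigma y),\qquad\sigma(W_{f,g}(y))=W_{f,g}(t_\sigma y).
$$
Here $t_\sigma=\operatorname{diag}(t,t,1,1)$, and $t\in\widehat\Z^\times$ is determined by the action of $\sigma$ on roots of unity. This element lies in $H(\widehat\Z)$, commutes with $\gamma$, normalizes $Z_GU$ and preserves the measure. Hence $I_c$ is stable under $\operatorname{Aut}(\C)$, and $\sigma(J_\Sigma(\phi))=J_\Sigma(\sigma\phi)$. It follows that $I_c$ is spanned by $I_c\cap I_\Q$, and that $J_\Sigma$ maps this intersection to $L$. So $J_\Sigma(\phi)\in L^\times$ for some $\phi\in I_c\cap I_\Q$. This proves Proposition \ref{zeta}. \qed

\section{Computation of the regulator}\label{sec reg}

We use the following description of Hodge theory on a Shimura variety \cite[\S2]{Harris}, \cite{HZ}. Consider the complex of smooth forms, with coefficients in an automorphic local system, all of whose derivatives have moderate growth. Filter it by the first index of the type. The result is filtered quasi-isomorphic to the logarithmic de Rham complex, compatibly with pull-backs. So it computes the Hodge filtration, and its differential is strict. By conjugation, the same holds for the filtration $\overline\Fil$ by the second index. The forms $E(\phi)$, $\Phi(\phi)$ and $E'(\phi)$ belong to this complex.

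\begin{thm}\label{regulator}
For every $\phi\in I_\Q$ we have $\beta(r_{\mathcal D}(\Xi(\phi)))=\pm J(\phi)$.
\end{thm}

\begin{proof}
Let $C$ be the fibre of $u_\phi$. As $S$ is affine, there is an exact sequence of mixed Hodge structures
\begin{equation}\label{cone}
H^2(\cN)\to H^2(S,V')\to H^3(C)\to H^3(\cN)\to0 .
\end{equation}
Consider the linear form
$$
\kappa(x)=(2\pi i)^{-2}\int_{S(\C)}x\wedge\omega_f^-\omega_g^-
$$
on $H^2(S,V')\otimes\C$. It is the projection to $(M(f)\otimes M(g))(-j)$ followed by the pairing with $\omega_f^-\omega_g^-$. It only detects the Hodge type $(a+b+2+j,j)$. In particular it kills $\overline\Fil^{m+1}$, since $j\leq m$. It also kills the image of $H^2(\cN)$, which is of Tate type by Proposition \ref{structure}.

Modulo this image, the regulator of $\Xi(\phi)$ is the class of the extension obtained from \eqref{cone} by pulling back along $\mathrm{Eis}_h$ and projecting to $(M(f)\otimes M(g))(-j)$. Such a class is represented by $r=s_F-s_\R$, where $s_F$ is a section respecting $\Fil$ and $s_\R$ is a real section. On $M_{\dR}\otimes\R$, conjugation with respect to $M_B(n)\otimes\R$ is $(-1)^nF_\infty$. Hence $r-(-1)^nF_\infty r=s_F-\overline{s_F}$. The vector $\omega_h$ has type $(\ell+m+3,m+1)$ in $M(h)(-m-1)$. We conclude that
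$$
\beta(r_{\mathcal D}(\Xi(\phi)))=\pm\kappa(x-x'),
$$
where $x\in\Fil^{\ell+m+3}H^3(C)$ and $x'\in\overline\Fil^{m+1}H^3(C)$ are any two lifts of the class of $E(\phi_0)$.

We represent classes on $C$ by pairs of forms, with differential $D(\alpha,\alpha')=(d\alpha,u_\phi\alpha-d\alpha')$. A holomorphic $3$-form vanishes on a surface, so we may take $x=(E(\phi_0),0)$. The form $u_\phi E'(\phi_0)$ is exact and lies in $\overline\Fil^{m+1}$. By strictness it equals $d\Psi$ for some $\Psi\in\overline\Fil^{m+1}$, and we may take $x'=(E'(\phi_0),\Psi)$. By \eqref{EEprime},
$$
x-x'+D(\Phi(\phi_0),0)=\bigl(0,\ \br(\iota^*\Phi(\phi))-\Psi\bigr).
$$
Finally, $\Psi\wedge\omega_f^-\omega_g^-$ vanishes identically, because $\Psi$ has no component of type $(a+b+2+j,j)$. Thus $\kappa(x-x')=J(\phi)$.
\end{proof}

\section{Application to Beilinson's conjecture}\label{sec application}

We can now prove Theorem \ref{intro thm} in the following form.

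\begin{thm}\label{main}
Under the hypotheses of Theorem \ref{intro thm}, there exists $\phi\in I_\Q$ such that the regulator of $\Xi(\phi)\in H^{w+1}_{\mathcal M}(W,\Q(n))$ generates $L(f\otimes g\otimes h,n)\cdot\mathcal D(M,n)$.
\end{thm}

\begin{proof}
Choose $\phi$ as in Proposition \ref{zeta}. The integer $m+2$ is odd and at most $\ell+2$, so it is critical for $\Ad h$. Sturm's theorem \cite{Sturm} and \eqref{Qh} give
$$
L(\Ad h,m+2)\in\pi^{2(m+2)+\ell+2}(h,h)\,\Q^\times=\pi^{2m+4}Q_h\,\Q^\times .
$$
By Theorem \ref{regulator},
$$
\beta(r_{\mathcal D}(\Xi(\phi)))\in L(f\otimes g\otimes h,n)\,\pi^{-2m-4}Q_h^{-1}L^\times .
$$
The result follows from Lemma \ref{periods}.
\end{proof}

The regulator is non-zero, since $n$ lies in the region of absolute convergence.

\begin{cor}\label{adjoint}
Let $(h,m)$ be as in Theorem \ref{intro thm}. Let $f$ be a newform of weight $a+2$, of any level and character, with $\ell-m\leq2a\leq\ell+m$. Then Conjecture \ref{conj} holds for $\Ad M(f)\otimes M(h)$ at $s=\frac{\ell+m}{2}+2$.
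\end{cor}

\begin{proof}
Apply Theorem \ref{main} with $g$ the complex conjugate of $f$. Then
$$
M(n)=(\Ad M(f)\otimes M(h))(s)\oplus M(h)(s).
$$
The second summand is critical. Its $L$-value is non-zero and satisfies Deligne's conjecture \cite[\S7]{Del}. Both the $L$-value and the line $\mathcal D$ are multiplicative in direct sums, so we may divide by this summand.
\end{proof}

\begin{cor}
Let $E_1$ and $E_2$ be elliptic curves over $\Q$, and let $W'$ be the five-dimensional Kuga--Sato variety of level $4$. There is a class in $K_4(E_1\times E_2\times W')^{(6)}_\Q$ whose regulator computes $L(E_1\otimes E_2\otimes h_6,6)$ up to a non-zero rational factor, as Beilinson's conjecture predicts. The same holds for $L(\Sym^2E_1\otimes h_6,6)$, with $E_2=E_1$.
\end{cor}

\begin{proof}
Take $a=b=0$ and $\ell=m=3$ in Theorem \ref{main} and Corollary \ref{adjoint}, and push forward along modular parametrizations.
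\end{proof}

\begin{rem}
\begin{enumerate}
\item No hypothesis on the bad Euler factors is needed, in contrast with \cite{BC}. The reason is that we use all Hecke translates of $\mathrm{Eis}_h$, rather than one prescribed vector.
\item The list of pairs $(h,m)$ comes from Proposition \ref{sextics}. In large weight or level, Siegel cusp forms contribute to the motive $\cN$, and Lemma \ref{splitting} no longer applies. To argue in the same way for every $h$, one would need to know that a Hecke operator which kills the realization of that contribution is nilpotent on the motive. We have not proved this.
\end{enumerate}
\end{rem}

\end{document}
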